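\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SLtwo}{SL_2}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\yy}{\mathcal{Y}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The number of basic invariants of a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the complex binary form of degree $n$ has $\exp(n^{1/2+o(1)})$ basic invariants, and that the same estimate holds for its basic covariants. Thus Kac's lower bound by the partition function has the correct exponent.
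\end{abstract}

\section{Introduction}
{\bf Basic invariants}\\[1pt]
Write $\nu(n)$ and $\gamma(n)$ for the minimal numbers of generators of the algebras of invariants and of covariants of the complex binary form of degree $n$. They have been computed case by case since the nineteenth century. For $n=2,\ldots,10$ one has
$$\nu(n)=1,\ 1,\ 2,\ 4,\ 5,\ 30,\ 9,\ 92,\ 106,$$
the last two values being due to Brouwer \& Popoviciu \cite{BP9,BP10}. Lercier \& Olive \cite{LO} found $\gamma(9)=476$ and $\gamma(10)=510$.

For general $n$ the known results are mostly lower bounds. Kac \cite{Kac} showed that $\nu(n)\ge p(n-2)$ for odd $n$, where $p$ is the partition function, and Dixmier, Erd\H{o}s \& Nicolas \cite{DEN} refined this. Popov \cite{Po} gave bounds for even $n$, and Howe \cite{Ho} counted the basic invariants of a fixed degree. In the other direction, a polynomial bound for the degrees, such as that of Jordan \cite{Jo}, only gives $\exp(O(n\log n))$. Kadish \cite{Kad} obtained $\exp(O(\sqrt n\log n))$ for the invariants of the diagonal torus. These are spanned by monomials, so that Olson's theorem on zero sums \cite{Ol} applies. We determine the exponent for $\SLtwo$ itself.

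\begin{theorem}\label{main}
There is a constant $c>0$ such that for each $\varepsilon>0$ and all sufficiently large $n$
$$\exp(c\,n^{1/2})\le\nu(n)\le\gamma(n)\le\exp(n^{1/2+\varepsilon}).$$
\end{theorem}

\noindent
The new part is the upper bound. It follows that the homological dimension of the algebra of invariants, which is $\nu(n)-n+2$ by \cite{Po}, also equals $\exp(n^{1/2+o(1)})$. The proof gives no explicit threshold for $n$, and does not decide whether $\log\nu(n)=O(\sqrt n)$.

\medskip\noindent
{\bf Method}\\[1pt]
An invariant orthogonal to all products satisfies a functional equation. We study this equation at a point $v$ where the invariant is largest on a sphere, and find that many rotations almost fix $v$. Then $v$ lies near one of a few subspaces of small dimension, and we can count.

Several steps adapt known ideas. Lemma \ref{finite} uses Benson's form of Fogarty's proof of the Noether bound \cite{Fo}. Section 5 uses the positivity behind the recurrence criterion of Chung \& Fuchs \cite{CF}, and Gaussian averaging in the spirit of Banaszczyk \cite{Ba}. Lemma \ref{comm} is modelled on Gleason's commutator estimate \cite{Gl}, and Lemma \ref{polar} contains an argument of Solovay-Kitaev type \cite{Ki}.

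\medskip\noindent
{\bf Contents}\\[1pt]
Section 2 has the lower bound and the functional equation. Section 3 reduces the theorem to Proposition \ref{cover}, which says that the rotations almost fixing $v$ are numerous at every resolution. Section 4 shows how to discard finitely many cosets, and Section 5 treats the finest resolution. In Section 6 we suppose that the proposition fails, and find a gap in the set of rotation angles. Sections 7 and 8 produce an angle in this gap.

\section{Primitive invariants}
Let $V_n$ be the space of binary forms of degree $n$, and put $V=V_n\oplus V_1$. The algebra of covariants is $R=\oo(V)^{\SLtwo}$, which we grade by total degree. It maps onto $\oo(V_n)^{\SLtwo}$, so that $\nu(n)\le\gamma(n)$. By \cite{Jo}, or by \cite{De}, it is generated in degrees at most $n^{O(1)}$.

For odd $n$ the lower bound in Theorem \ref{main} is Kac's. His method also covers $n=2k$. By Luna's slice theorem, $\nu(n)$ is at least the number of basic invariants of the slice representation at $x^ky^k$. The stabilizer is the diagonal torus or its normalizer, and the slice has coordinates $a_i$ of weight $2i$ for $2\le|i|\le k$. A partition $\lambda$ of $k$ with all parts in $\{2,\ldots,k-1\}$ gives an indecomposable torus invariant $a_{-k}\prod a_{\lambda_i}$, and the Weyl element maps none of these monomials to one of the same kind. Hence $\nu(n)\ge p(k)-p(k-1)-1$, which suffices.

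Let $K=\mathrm{SU}_2$, with Lie algebra $\kk$ and Haar measure of mass 1. Fix a $K$-invariant Hermitian form on $V$, linear in the first argument, and give polynomials the corresponding apolar inner product. Call $T\in R_d$, $d>0$, {\em primitive} if it is orthogonal to $R_iR_{d-i}$ for $0<i<d$. Then $\gamma(n)$ is the sum over $d$ of the dimensions of the spaces of primitive invariants.

\begin{lemma}\label{add}
If $T$ is primitive, then $\int_KT(x+gy)\,dg=T(x)+T(y)$ for all $x,y\in V$.
\end{lemma}
\begin{proof}
The integral lies in $\bigoplus_i R_i\otimes R_{d-i}$. Its inner product with $A(x)B(y)$, where $A\in R_i$ and $B\in R_{d-i}$, equals that of $T(x+y)$ with $A(x)B(y)$, which equals that of $T$ with $AB$. So only the terms $i=0,d$ remain.
\end{proof}

Let $T\ne0$ be primitive of degree $d$. Choose $v$ where $|T|$ is maximal on the sphere $\|v\|^2=d$, and scale $T$ so that $T(v)=1$. From $|T(x)|\le(\|x\|^2/d)^{d/2}$ we get
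\begin{equation}\label{local}
T(v+w)=e^{\ip wv}E(w),\qquad E(0)=1,\qquad |E(w)|\le e^{\|w\|^2/2},
\end{equation}
with $E$ entire. The differential of $E$ vanishes at $0$, and $T$ is invariant, so
\begin{equation}\label{moment}
\ip{\xi v}v=0\qquad(\xi\in\kk).
\end{equation}
For $g\in K$ and $y\in V$ put
$$\sigma(g)=\|gv-v\|,\qquad \psi_y(g)=\ip{(1-g)y}v,\qquad \psi=\psi_v.$$
Then $\sigma(g^{-1})=\sigma(g)$, $\sigma(gh)\le\sigma(g)+\sigma(h)$, $\re\psi=\frac12\sigma^2$, and
\begin{equation}\label{cocycle}
\psi_y(gh)=\psi_y(g)+\psi_y(h)-\ip{(1-h)y}{(1-g^{-1})v}.
\end{equation}
Let $|g|\in[0,\pi]$ be the angle of the rotation $\Ad g$, and call $|g^{-1}h|$ the distance of $g$ and $h$. Normalize the Euclidean norm on $\kk$ so that $|e^\xi|=|\xi|$ near $0$. The operator norm of $\xi$ on $V$ is $n|\xi|/2$. If $n|\xi|\le1$, then by \eqref{moment}
\begin{equation}\label{tiny}
\tfrac12\|\xi v\|\le\sigma(e^\xi)\le\|\xi v\|,\qquad
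\psi(e^\xi)=\tfrac12\|\xi v\|^2\,(1+O(n|\xi|)).
\end{equation}

\section{The approximate stabilizer}
Consider any sequence of triples $(n,T,v)$ as above, with $n\to\infty$ and $\sqrt n\le d\le n^{O(1)}$, and fix a nonprincipal ultrafilter on the index set. All objects other than constants depend on the index. Limits are taken along the ultrafilter, and assertions are meant for a set of indices belonging to it.

Write $a\lesssim b$ if $a\le n^\delta b$ for every constant $\delta>0$, and $a\ll b$ if $a\le n^{-\delta}b$ for some constant $\delta>0$. For positive $a,b$ exactly one of $a\ll b$ and $a\gtrsim b$ holds. A quantity is {\em negligible} if it is $O(n^{-A})$ for every constant $A$.

Let
$$\Gamma(X)=\{g\in K:\sigma(g)^2\le X\},$$
and let $N_r(X)$ be the largest number of points of $\Gamma(X)$ with mutual distances greater than $r$. Call $D=n^x$, with $0<x<\frac12$ constant, {\em regular} if $N_r(X)\lesssim N_r(D)$ whenever $X\lesssim D$ and $1/n\le r\le1$. All but countably many $x$ have this property. Indeed, for $r$ a rational power of $n$ the function $x\mapsto\lim\log_nN_r(n^x)$ is monotone, and $N_{r'}\le N_r=O((r'/r)^3N_{r'})$ for $r\le r'$.

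\begin{proposition}\label{cover}
If $D$ is regular and $1/n\le r\le1$, then $N_r(D)\gtrsim D/(nr)$.
\end{proposition}

The proof occupies Sections 4--8.

\subsection{Proof of Theorem \ref{main}}
Take a regular $D=n^x$ with $x>\frac12-\varepsilon$, and a set $\Sigma\subseteq\Gamma(D)$ that realizes $N_{1/n}(D)$. Suppose that $k$ points of $\Sigma$ lie within distance $r$ of some $g\in\Sigma$. Translate them by $hg^{-1}$, where $h$ runs through a set realizing $N_{3r}(D)$. This shows that $kN_{3r}(D)\le N_{1/n}(9D)\lesssim|\Sigma|$, and so $k/|\Sigma|\lesssim nr/D$ by Proposition \ref{cover}.

The character $\chi$ of $V$ satisfies $\chi(g)=O(\min(n,1/|g|))$. Summing over dyadic $r$, we see that the mean of $|\chi(g^{-1}h)|$ over $g,h\in\Sigma$ is $\lesssim n/D$.

Let $A$ be the operator on $V$ obtained by averaging $\lceil\sqrt n\,\rceil$ independent random elements of $\Sigma$. For some choice we have $\tr A^*A\lesssim n/D$. Move the chosen elements into a fixed sufficiently fine subset of $K$ of size $n^{O(1)}$. The estimate persists, and they now lie in $\Gamma(2D)$.

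Let $W$ be the span of the eigenvectors of $\frac12(A+A^*)$ with eigenvalue at least $\frac12$. Then $\dim W\le4\tr A^*A\le n^{1/2+\varepsilon}$. Write $v=v_1+v_2$ with $v_1\in W$ and $v_2\perp W$. From $\re\ip{(1-A)v}v\le D$ we get $\|v_2\|^2\le2D$. The polynomial $T(v_1+zv_2)$ equals 1 at $z=1$, and by \eqref{local} its modulus is at most $e^{3D}$ for $|z|=2$. By Schwarz's lemma its order at $z=0$ is less than $5D$.

The sequence was arbitrary. So for all large $n$ there is a family of $n^{O(\sqrt n)}$ subspaces $W$, of dimension at most $n^{1/2+\varepsilon}$, such that no nonzero primitive invariant of degree $d\ge\sqrt n$ vanishes to order at least $5\sqrt n$ along all of them. Each $W$ imposes at most $(d+1)^{\dim W}(n+4)^{5\sqrt n}$ linear conditions. For $d<\sqrt n$ we have $\dim R_d\le(n+3)^{\sqrt n}$. Hence $\log\gamma(n)=O(n^{1/2+\varepsilon}\log n)$, for every $\varepsilon>0$. \qed

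\section{Removing a finite group}
In this section and the next, $1\le Y_1\ll Y\le\sqrt n$. We are given a constant finite group $Q$ of order $M$, and a locally constant map $q:\Gamma(Y)\to Q$ such that $q(gh)=q(g)q(h)$ whenever $g,h,gh\in\Gamma(Y)$. Put $G=q^{-1}(1)$.

\begin{lemma}\label{finite}
Let $1\ll Z\ll Y$. For $1\le i\le M$ let $p_i=(s_iv+z_i)/Z$, where the $s_i$ lie in a constant compact subset of $(0,\infty)$ and $\|z_i\|^2\le Y_1$. Put
$$\Phi(g_1,\ldots,g_M)=T\Big(v+\sum_i(g_i-1)p_i\Big).$$
Then $\int_{G^M}\Phi$ is negligible, uniformly in the $p_i$.
\end{lemma}
\begin{proof}
By \eqref{local}, on $K^M$ we have $\log|\Phi|\le\sum_i(-\frac14s_i\sigma(g_i)^2+O(Y_1))/Z$. So $\Phi$ is negligible outside $\Gamma(Y/4)^M$. For $a_1,\ldots,a_M\in Q$ let $I(a_1,\ldots,a_M)$ be the integral of $\Phi$ over $\prod q^{-1}(a_i)$.

Take a nonempty set $A$ of indices, and substitute $g_i=gk_i$ for $i\in A$. By Lemma \ref{add}, the integral of $\Phi$ over $g\in K$ is
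$$T\Big(\sum_{i\in A}k_ip_i\Big)+T\Big(v-\sum_{i\in A}p_i+\sum_{i\notin A}(g_i-1)p_i\Big).$$
Both terms are negligible: the first argument has norm $o(\sqrt d)$, and by \eqref{local} the second term has modulus at most $e^{-cd/Z}$ for a constant $c>0$.

Now fix $j\in A$, put $k_j=1$, and integrate over $k_i\in q^{-1}(a_j^{-1}a_i)$ for the other $i\in A$ and over $g_i\in q^{-1}(a_i)$ for $i\notin A$. On $\Gamma(Y/4)^M$ the condition on $k_i$ says that $q(g_i)=q(g_j)a_j^{-1}a_i$. We find that
\begin{equation}\label{rel}
\sum_{a\in Q}I\big((aa_i)_{i\in A},(a_i)_{i\notin A}\big)\quad\text{is negligible.}
\end{equation}
Extend $I$ multilinearly to the group algebra, and write $Q=\{b_1,\ldots,b_M\}$. Then $I(1-ab_1,\ldots,1-ab_M)=0$ for each $a\in Q$, since one argument is zero. Expand and sum over $a$. This gives $M\cdot I(1,\ldots,1)$ and, up to sign, $2^M-1$ sums of the form \eqref{rel}.
\end{proof}

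Let $\yy$ be the set of $y\in V$ such that $\|y\|^2\le Y_1$ and
$$\|(h-1)y\|\le\sigma(h),\qquad|\re\psi_y(h)|\le\sigma(h)^2\qquad\text{for all }h\in G.$$
These are the directions in which we shall perturb $v$. Put
$$\omega(g)=1+|\psi(g)|+\sup_{y\in\yy}|\psi_y(g)|,$$
so that $\sigma^2\le2\omega$. By \eqref{cocycle}, for $y\in\yy\cup\{v\}$ and $g_i\in G$,
\begin{equation}\label{quasi}
\Big|\psi_y(g_1\cdots g_k)-\sum\psi_y(g_i)\Big|\le\Big(\sum\sigma(g_i)\Big)^2.
\end{equation}
In particular, for $g,h\in G$ and $t\ge1$ we have $\omega(g^{\pm1}h)=O(\omega(g)+\omega(h))$, $\omega(g^t)=O(t^2\omega(g))$, and $\omega(hgh^{-1})=O(\omega(g)+\sigma(h)^2)$.

\section{A growth estimate}
\begin{proposition}\label{growth}
If $1\le X\ll Y$, then $G$ contains $\gtrsim X$ elements with $\omega\lesssim X$ and mutual distances greater than $1/n$.
\end{proposition}
\begin{proof}
We may suppose that $X\gg1$.

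\medskip\noindent
Step 1: finitely many directions suffice.

\noindent
As long as possible, choose $g_i\in G\cap\Gamma(2X)$ and $y_i\in\yy$ such that
$$|\im\psi_{y_j}(g_i)|\le X\quad(j<i),\qquad|\im\psi_{y_i}(g_i)|>X\log^4n.$$
Suppose that $m\le\log^{3/2}n$ pairs have been chosen, and consider the products $g_1^{e_1}\cdots g_m^{e_m}$ with $e_i\in\{0,1\}$. If two exponent sequences first differ at $j$, then by \eqref{quasi} the values of $\psi_{y_j}$ differ by at least $X$. The $\psi_{y_j}$ have Lipschitz constant $n^{O(1)}$ on $K$, so $2^m\le n^{O(1)}$. The process therefore stops with $m=O(\log n)$. Put
$$\Psi(g)=\psi(g)+X^{-1}\sum_{j=1}^m(\im\psi_{y_j}(g))^2.$$
Because it stopped, each $g\in G$ with $|\Psi(g)|\le X$ has $\omega(g)\lesssim X$.

\medskip\noindent
Step 2: reduction to volumes.

\noindent
Let $U(Z)$ be the measure of $\{g\in G:|\Psi(g)|\le Z\}$. If $\|\xi v\|^2\le Y$, then $e^\xi\in G$, since $q$ is locally constant. For $y\in\yy$ differentiation gives $\|\xi y\|\le\|\xi v\|$, whence $\psi_y(e^\xi)=-\ip{\xi y}v+O(\|\xi v\|^2)$. Let $n^2L_1,n^2L_2,n^2L_3$ be the eigenvalues of the quadratic form
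$$B(\xi)=\tfrac12\|\xi v\|^2+X^{-1}\sum_j(\im\ip{\xi y_j}v)^2$$
on $\kk$. Up to a bounded factor, the volume of $\{\xi:|\xi|\le1/n,\ B(\xi)\le Z\}$ is
$$\ell(Z)=n^{-3}\prod_i\min(1,\sqrt{Z/L_i}).$$
By \eqref{tiny} we have $U(1)\gtrsim\ell(1)\ge n^{-O(1)}$. If $g$ and $ge^\xi$ both lie in $G$ and have $|\Psi|\le X$, where $|\xi|\le1/n$, then $\omega(e^\xi)\lesssim X$ and hence $B(\xi)\lesssim X$. So a ball of radius $1/n$ contributes $\lesssim\ell(X)$ to $U(X)$. It remains to show that $U(X)\gtrsim X\ell(X)$.

Let $1\ll Z_1\ll Z_2\ll X$, where $k$ of the $L_i$ are $\gg Z_2$ and the others are $\ll Z_1$. On a logarithmic scale, four or fewer such intervals $[Z_1,Z_2]$ fill all but an arbitrarily small part of $[1,X]$. On each of them $\ell(Z)$ is proportional to $Z^{k/2}$. As $U$ is monotone, it suffices to prove
$$U(Z_2)/U(Z_1)\gtrsim(Z_2/Z_1)^{1+k/2}.$$
Suppose not. Then $U(Z_2)Z_2^{-\alpha}\ll U(Z_1)Z_1^{-\alpha}$ for a constant $\alpha$ with $0<\alpha<1+k/2$. Let $Z$ maximize $U(Z)Z^{-\alpha}$ on $[Z_1,Z_2]$. Then $Z\ll Z_2$, and
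\begin{equation}\label{slow}
U(tZ)\le t^\alpha U(Z)\qquad(1\le t\le Z_2/Z).
\end{equation}
Since $n^{-O(1)}\le U(Z)$ and $U\le1$, the same inequality with a larger constant exponent holds for all $t\ge1$.

\medskip\noindent
Step 3: a positive integral.

\noindent
Identify the span of the eigenvectors belonging to the $k$ large $L_i$ with $\R^k$, in such a way that $B/Z$ becomes $\xi\cdot\xi$. Bounded $\xi\in\R^k$ have operator norm $\ll1$ on $V$. For $g\in G$ define a polynomial $P_g$ on $\R^k$ by
\begin{align*}
ZP_g(\xi)={}&\psi(g)+\ip{\xi v}{(1-g^{-1})v}+\tfrac12\|\xi v\|^2\\
&+X^{-1}\sum_j\big(\im\psi_{y_j}(g)-\im\ip{\xi y_j}v\big)^2.
\end{align*}
Its quadratic part is $\xi\cdot\xi$, its constant term is $\Psi(g)/Z$, its linear coefficients are $O(|P_g(0)|^{1/2})$, and $\re P_g\ge0$. If $P_g(0)$, $\xi$ and $\xi'$ are bounded, then \eqref{cocycle}, \eqref{tiny} and \eqref{quasi} give
$$\Psi(ge^\xi e^{\xi'})/Z=P_g(\xi+\xi')+o(1).$$
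Here we use that $Z\ll X$, and that $\ip{\xi'v}{\xi v}$ is real by \eqref{moment}. Consequently $P_{ge^\xi}(\xi')=P_g(\xi+\xi')+o(1)$.

Push the measure $dg/U(Z)$ on $G$ forward by $g\mapsto P_g$, and let $\mu$ be the vague limit. It is a nonzero measure on the set of polynomials $P$ with quadratic part $\xi\cdot\xi$ and $\re P\ge0$. It is invariant under translation of the variable, which is a free and proper action of $\R^k$. By \eqref{slow} the integral
$$\Lambda=\int(1+P(0))^{-1-k/2}\,d\mu(P)$$
converges absolutely. We integrate first along the orbits. Write $P(\xi)=z+(\xi-\xi_0)\cdot(\xi-\xi_0)$ with $\xi_0\in\C^k$. Then $\re z\ge0$, and with positive constants $c,c'$ we have
$$\int_{\R^k}(1+P(\xi))^{-1-k/2}d\xi=c\int_0^\infty\!\!\int_{\R^k}s^{k/2}e^{-s-sP(\xi)}d\xi\,ds=\frac{c'}{1+z}.$$
Hence $\re\Lambda>0$.

\medskip\noindent
Step 4: the same integral vanishes.

\noindent
Let $\theta\in C_c^\infty(0,\infty)$, with Laplace transform $\hat\theta$. Take a constant $\delta>0$ with $n^{10\delta}\le\min(Z,X/Z)$. Apply Lemma \ref{finite} to
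$$p_i=\frac{s_i}Z\,v+\frac1{\sqrt{ZX}}\sum_jb_{ij}y_j,\qquad b_i\in\R^m,\quad|b_i|\le n^\delta.$$
Integrate each pair $(s_i,b_i)$ against the weight $\theta(s)(4\pi s)^{-m/2}e^{-|b|^2/4s}$, cut off smoothly between $|b|=\frac12n^\delta$ and $|b|=n^\delta$.

By \eqref{local} and the definition of $\yy$, on $G^M$ we have $|\Phi|\le\exp(-\sum s_i\sigma(g_i)^2/4Z)$. So only tuples with all $\sigma(g_i)^2\le n^\delta Z$ matter. Let $\tau(g)\in\R^m$ have coordinates $\im\psi_{y_j}(g)/\sqrt{ZX}$, so that $\Psi/Z=\psi/Z+|\tau|^2$. For these tuples \eqref{local} gives
$$\Phi=(1+\epsilon)\prod_i\exp\big(-s_i\psi(g_i)/Z-\sqrt{-1}\,b_i\cdot\tau(g_i)\big),$$
where $\epsilon$ is holomorphic in the $s_i,b_i$, and is $O(n^{-\delta})$ for complex $s_i=O(1)$ and $|b_i|\le2n^\delta$.

The term 1 integrates to $\prod\hat\theta(\Psi(g_i)/Z)$, with a negligible error. For the term $\epsilon$, integrate by parts a bounded number of times, using for each $i$ the variable among $s_i,b_{i1},\ldots,b_{im}$ whose coefficient in the exponent is largest. Derivatives of $\epsilon$ are $O(n^{-\delta})$ by Cauchy's estimate, and those of the weight have $L^1$-norm $m^{O(1)}$. So this term is $\lesssim n^{-\delta}\prod(1+|\Psi(g_i)|/Z)^{-A}$ for every constant $A$. Its integral over $G^M$ is therefore $o(U(Z)^M)$.

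Divide by $U(Z)^M$ and pass to the limit. We obtain $\int\hat\theta(P(0))\,d\mu=0$. Finally, let $\theta$ run through the partial sums of a smooth dyadic decomposition of $s^{k/2}e^{-s}$. The $\hat\theta(z)$ are uniformly $O((1+|z|)^{-1-k/2})$ for $\re z\ge0$, and dominated convergence gives $\Lambda=0$. This contradicts Step 3.
\end{proof}

\section{A gap}
From now on suppose that Proposition \ref{cover} is false for a regular $D$. Then $\Delta(r)=D/(nrN_r(D))$ is $\gg1$ for some $r$. Fix $r\in[1/n,1]$ so as to maximize $\Delta(r)r^\eta$, up to a factor 2. If the constant $\eta>0$ is small enough, then $\Delta:=\Delta(r)\gg1$. Since $N_r(D)\ge1$, we have $r\ll D/n$, and hence
$$nr^2\ll1.$$
Call $g\in K$ {\em small} if $|g|\le r$. Then $g=\pm e^{\log g}$, with $\log g\in\kk$ of length $|g|$.

\begin{lemma}\label{gap}
If $Z\ll D$ and $g\in\Gamma(Z)$ is small, then $|g|\lesssim r\sqrt{Z/D}$.
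\end{lemma}
\begin{proof}
Otherwise choose $r'$ with $r\ll r'\le\min(1,|g|\sqrt{D/Z})$. The powers $g^t$ with $0\le t|g|\le r'/3$ lie in $\Gamma(D)$, and $\gtrsim r'/r$ of them have mutual distances greater than $r$. Translating them by a set that realizes $N_{r'}(D)$ gives $N_r(4D)\gtrsim(r'/r)N_{r'}(D)$. Thus $\Delta(r')\gtrsim\Delta(r)$, against the choice of $r$.
\end{proof}

So, as long as we stay in some $\Gamma(Z)$ with $Z\ll D$, products of small elements are small, and $|g^t|=t|g|$ for small $g$.

\begin{lemma}\label{group}
We have $nr\gg1$. There are $Y\ll D$ and a finite subgroup $F$ of $\mathrm{SO}_3$ with
\begin{equation}\label{order}
|F|\ll\frac{\sqrt{YD}}{nr}\le Y
\end{equation}
and with the following properties. Distinct elements of $F$ are at least $r/2$ apart. Each element of $\Ad\Gamma(Y)$ is within $o(r)$ of $F$. Each element of $F$ is within $o(r)$ of $\Ad\Gamma(O(Y))$.
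\end{lemma}
\begin{proof}
Put $H=\sqrt D/(nr)$, $Z_0=\max(1,H^2)$ and $\rho(Z)=N_r(Z)/\sqrt Z$. If $1\le Z\ll Z_0$, apply Proposition \ref{growth} with $Y=D$, $X=Z$ and $Q$ trivial. By Lemma \ref{gap} the elements found are more than $r$ apart. Hence $N_r(Z_0)\gtrsim Z_0$; this is trivial if $Z_0\lesssim1$. Thus $\rho(Z_0)\gtrsim H$, while $\rho(D)=H/\Delta$. Any $Z\le D$ with $\rho(Z)\gg\rho(D)$ satisfies $Z\ll D$. In particular $Z_0\ll D$, and $nr\gg1$.

Let $Z_1$ be the largest power of 2 in $[Z_0,D]$ with $\rho(Z_1)\ge H\Delta^{-1/2}$. Take a constant $\eta'>0$ with $D^{\eta'}\le\Delta^{1/4}$, and let $Y$ maximize $\rho(Y)Y^{\eta'}$ among the powers of 2 in $(Z_1,D]$. Comparison with $2Z_1$ shows that $\rho(Y)\gtrsim H\Delta^{-3/4}$, so $Y\ll D$. Moreover,
$$N_r(Y)\ll H\sqrt Y\le Y,\qquad N_r(L^2Y)\le L^{1-2\eta'}N_r(Y)$$
for each constant power $L$ of 2.

Among the elements with $\sigma^2\lesssim Y$, identify $g$ and $h$ when $g^{-1}h$ is small. By Lemma \ref{gap} this is an equivalence relation compatible with products. Let $B_j$ be the set of classes meeting $\Gamma(j^2Y)$. Then $|B_j|=N_r(j^2Y)$ and $B_iB_j\subseteq B_{i+j}$. If for each $j<L$ there is an $a_j\in B_{j+1}\setminus B_j$, then $a_3B_1,a_6B_1,\ldots$ are disjoint, and $|B_L|\ge L|B_1|/4$. For large $L$ this is impossible. So $B_{j+1}=B_j$ for some $j<L$, and $B_1$ generates a finite group contained in $B_j$.

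A choice of representatives maps this group to $\mathrm{SO}_3$, multiplicatively up to an error $\ll r$. By Grove, Karcher \& Ruh \cite{GKR}, a map from a finite group to $\mathrm{SO}_3$ that is multiplicative up to a sufficiently small $\epsilon$ lies within $O(\epsilon)$ of a homomorphism, with absolute constants. Let $F$ be the image of this homomorphism.
\end{proof}

If $|F|$ is bounded, let $F_0=1$. Otherwise $F$ is cyclic or dihedral, and we let $F_0$ be its largest cyclic subgroup, so that $|F_0|\to\infty$. In both cases $Q=F/F_0$ has bounded order, and so may be taken constant. Passing to the nearest element of $F$ defines a map $q:\Gamma(Y)\to Q$ as in Section 4. By \eqref{order} we can choose $Y_2\ll Y_1\ll Y$ so close to $Y$ that
\begin{equation}\label{target}
|F|\ll Y_2,\qquad\frac{Y_2}{n|F|}\gg r\sqrt{Y/D}.
\end{equation}
Henceforth $G$, $\yy$ and $\omega$ refer to these choices.

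\section{Powers of a small element}
The triangle inequality bounds $\sigma(g^t)^2$ quadratically in $t$. We need a linear bound. Let $J$ be a constant positive power of $n$ with $J^4Y\ll D$ and $J^2nr^2\ll1$.

\begin{lemma}\label{comm}
Let $1\le S^2\le Y$ and $g,h\in G\cap\Gamma(S^2)$, with $g$ small. Suppose that $h$ is small, or that $g$ commutes with some $f\in G\cap\Gamma(S^2)$ with $|f|\ge1$. Then $h^{-1}g^{-1}hg=e^\xi$, where $n|\xi|\ll1$ and $\|\xi v\|=O(S/J)$.
\end{lemma}
\begin{proof}
Give $\kk$ the norm $\|\xi\|_*=\|\xi v\|+J^2Sn|\xi|$. Since $\|(\Ad k\,\xi)v\|\le\|\xi v\|+n|\xi|\sigma(k)$, the operator $\Ad k$ has bounded norm when $\sigma(k)=O(J^2S)$.

Let $k$ be small, with $\sigma(k)=O(S)$, and put $\kappa=\log k$. For $j=\lfloor J^2\rfloor$ the element $k^j$ is small, and
$$\Ad k^j-\Ad k^{-j}=2\,\frac{\sin j|k|}{|k|}\,\ad\kappa.$$
So $\|\ad\kappa\|_*=O(J^{-2})$. This applies also to $\zeta=\log g$.

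Now take $j=\lfloor J\rfloor$. The commutator of $k^j$ and $g^j$ is within $O(r^2)$ of 1 and has $\sigma=O(JS)$. By \eqref{tiny} its logarithm has norm $O(JS)$. In the Campbell-Hausdorff series for this logarithm, every term after the first, $j^2[\kappa,\zeta]$, is obtained from the first by applying operators $j\ad\kappa$ and $j\ad\zeta$, which have norm $O(1/J)$. Hence $\|[\kappa,\zeta]\|_*=O(S/J)$, and
\begin{equation}\label{adj}
\|(\Ad k-1)\zeta\|_*=O(S/J).
\end{equation}

We claim that \eqref{adj} holds for $k=h$ under the second hypothesis as well. Let $\Pi$ be the orthogonal projection of $\kk$ on the plane perpendicular to the axis of $f$, so that
$$\Pi=\frac{(\Ad f^{-1}-1)(\Ad f-1)}{2-2\cos|f|}.$$
As $F_0$ is abelian, $k=h^{-1}fhf^{-1}$ is small. As $\Ad f$ fixes $\zeta$, we have $(\Ad f-1)\Ad h\,\zeta=\Ad h\,(\Ad k-1)\zeta$. So $\Pi\Ad h\,\zeta$ has norm $O(S/J)$, and likewise $\Pi\Ad h^{-1}\zeta$. The angle $\beta$ between $\zeta$ and $\Ad h\,\zeta$ is $O(r)$, and
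$$\Pi\Ad h\,\zeta-\Ad h\,\Pi\Ad h^{-1}\zeta=(1+\cos\beta)(\Ad h-1)\zeta.$$
This proves the claim.

Thus \eqref{adj} holds for $k=h^{\pm1}$ in both cases. The Campbell-Hausdorff series for $\exp(-\Ad h^{-1}\zeta)\exp\zeta$ now gives $\|\xi\|_*=O(S/J)$.
\end{proof}

\begin{proposition}\label{linear}
Let $g\in G$ be small, and $\omega(g)\le X\le X'\le Y_2$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] every $h\in G$ with $\sigma(h)^2<X'$ is small;
\item[(ii)] $g$ commutes with some $f\in G\cap\Gamma(X)$ with $|f|\ge1$.
\end{itemize}
Then $\omega(g^t)\lesssim tX$ for $1\le t\le X'/X$.
\end{proposition}
\begin{proof}
By \eqref{quasi}, applied to repeated squaring and the binary expansion of $t$, it suffices to show that $\sigma(g^t)^2\lesssim tX$ in this range. By the triangle inequality it suffices to do so for $t\le n^{-\delta}X'/X$, where $\delta>0$ is an arbitrary constant.

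Put $A(t)=\max_{l\le t}\sigma(g^l)^2/l$ and $J_0=\min(J,n^{\delta/3})$. We have $A(1)\le2X$. We show that, within this smaller range, $A(t_0)\lesssim X$ implies $A(t_1)\lesssim X$ for $t_1\le J_0t_0$. A bounded number of such steps completes the proof.

Let the maximum in $A(t_1)$ be attained at $t$, and put $S=\sigma(g^t)$. We may assume that $t>t_0$ and $S^2\ge X$. Then $\sigma(g^l)\le S$ for $l\le t$, and $S^2\lesssim J_0^2t_0X\ll X'$.

\medskip\noindent
Step 1: a vector $z$ with $\psi_z(g)$ large.

\noindent
Write $g=e^{ib}$ on $V$, with $b$ Hermitian and $\|b\|\le\pi$. Put
$$x=\frac1t\Big(\sum_{l=1}^{t-1}\sin lb+\tfrac12\sin tb\Big),\qquad z=xv.$$
Then $\|x\|\le1$ and $\|z\|\le S$. The identity $tx\sin b=\cos^2(b/2)(1-\cos tb)$ gives
\begin{equation}\label{phase}
|\im\psi_z(g)|\ge\frac{S^2-\sigma(g)^2}{2t}.
\end{equation}
We claim that for all $h\in G$
\begin{equation}\label{almost}
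\|(h-1)z\|=O(\sigma(h)+S/J),\qquad\re\psi_z(h)=O(\sigma(h)^2+S^2/J).
\end{equation}
For $\sigma(h)>S$ this follows from $\|z\|\le S$. Otherwise Lemma \ref{comm} applies to $g^l$ and $h$ for $|l|\le t$. With \eqref{tiny} it gives $hg^l=g^lhc_l$, where $\sigma(c_l)=O(S/J)$ and $\psi(c_l)=O(S^2/J^2)$. The first estimate follows since $\|(h-1)g^lv\|=\sigma(hc_l)$. For the second, note that
\begin{align*}
\re\psi_z(h^{-1})+\re\psi_z(h)&=\re\ip{(h-1)z}{(h-1)v},\\
\re\psi_z(h^{-1})-\re\psi_z(h)&=\re\ip{(hx-xh)v}v,
\end{align*}
and that $\psi(hg^l)-\psi(g^lh)=O(S^2/J)$ by \eqref{cocycle}.

\medskip\noindent
Step 2: a nearby vector in $\yy$.

\noindent
Put $p=v+az$, where $a>0$ is a small constant. Then \eqref{almost} gives
\begin{equation}\label{convex}
\re\ip{(h-1)p}{2v-p}\le-\tfrac14\sigma(h)^2+O(S^2/J)\qquad(h\in G).
\end{equation}
Let $w$ be the point nearest to $2v$ in the convex hull $C$ of $Gp$, and put $u=w-p$. The functional $\re\ip\cdot{2v-w}$ takes its maximum on $C$ at $w$. Hence
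$$\|u\|^2\le\re\ip{w-p}{2v-p}=O(S^2/J).$$
Moreover, $w$ is a convex combination of points $h_ip$ at which this functional is maximal. Comparing these with $p$ and using \eqref{convex}, we find $\sigma(h_i)=O(S)$.

So for $h\in G\cap\Gamma(Y/4)$ we have $hw\in C$, and $\re\ip{(h-1)w}{2v-w}\le0$. This says that $\|(h-1)w\|^2\le4\re\psi_w(h)$. The same holds for $h^{-1}$, and
$$\re\psi_w(h)+\re\psi_w(h^{-1})\le\|(h-1)w\|\,\sigma(h).$$
It follows that $\|(h-1)w\|\le2\sigma(h)$ and $0\le\re\psi_w(h)\le2\sigma(h)^2$. Thus $\frac13(w-v)$ satisfies the conditions defining $\yy$ for these $h$. It satisfies the remaining conditions because its norm is $O(S)$ and $S^2\ll Y_1$. As $w-v=az+u$, we conclude that
\begin{equation}\label{flat}
|a\psi_z(g)+\psi_u(g)|\le3X.
\end{equation}

\medskip\noindent
Step 3: the error $\psi_u(g)$.

\noindent
We have $\|(g^l-1)u\|=O(\sigma(g^l))$ for $l\le t$. Split the spectrum of $b$ into the part $|b|>\frac12$, labelled $l=1$, the parts $1/(2l)<|b|\le1/l$ for $l=2,4,8,\ldots\le t_0$, and a remainder on which $|b|\le1/t_0$. On part $l$ we have $|1-e^{ib}|=O(|1-e^{ilb}|^2/l)$, so that it contributes $O(\sigma(g^l)^2/l)$ to $\psi_u(g)$. The remainder contributes $O(\|u\|\sigma(g^{t_0})/t_0)$. Since $A(t_0)\lesssim X$ and $t\le Jt_0$, this gives
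$$|\psi_u(g)|\lesssim X+\sqrt{XS^2/t}.$$
With \eqref{phase} and \eqref{flat} we get $S^2/t\lesssim X+\sqrt{XS^2/t}$. Hence $A(t_1)=S^2/t\lesssim X$.
\end{proof}

\section{Closing the gap}
Two more lemmas are needed when $|F_0|\to\infty$. They deal with small elements that point mainly along the axis of $F_0$, and mainly across it.

\begin{lemma}\label{axis}
Let $X\le Y_2$ and $f\in G\cap\Gamma(X)$, with $|f|\ge1$. Let $g\in G$ be small, with $\omega(g)\lesssim X$. Write $\log g=\xi+\xi'$, with $\xi$ on the axis of $f$ and $\xi'$ perpendicular to it. If $|\xi|\ge|\xi'|$, then some small $g'\in G$ commutes with $f$ and satisfies $|g'|\ge|\xi|$ and $\omega(g')\lesssim X$.
\end{lemma}
\begin{proof}
There are a constant $k\ge2$ and integers $0\le a_1,\ldots,a_k\le\log n$ such that $\sum_j e^{ia_j|f|}=o(1)$. Indeed, if $\lim|f|/2\pi$ is rational, let $k$ be its denominator and $a_j=j$. If it is irrational, take $k=2$, $a_1=0$, and $a_2$ growing slowly, with $a_2|f|\to\pi$ modulo $2\pi$.

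Replace $g$ by $\prod_jf^{a_j}gf^{-a_j}$. The new logarithm is $k\xi+o(|\xi'|)$, since the commutator terms are $O(r|\xi'|)$. The new value of $\omega$ is $O(\omega(g)+X\log^2n)$. Repeat this. For any constant $A$, after $o(\log n)$ steps the perpendicular component is less than $n^{-A}$, and the axial component has not decreased. Throughout we have $\omega\lesssim X$, so the elements stay small and in $G$. For large $A$ we can now drop the perpendicular component, changing $\sigma$ and $\omega$ by $o(1)$.
\end{proof}

\begin{lemma}\label{polar}
Let $|F_0|\to\infty$, and let $g\in G$ be small. If the component of $\log g$ perpendicular to the axis of $F_0$ has length $\beta\gtrsim1/n$, then $n\beta^2\lesssim r\sqrt{Y/D}$.
\end{lemma}
\begin{proof}
By Lemma \ref{group} there is an $f\in\Gamma(O(Y))$, within $o(r)$ of $F_0$, whose angle $\phi$ satisfies $\phi\to0$ and $\phi\gtrsim1$. In particular, the component of $v$ in $V_1$ has squared norm $\lesssim Y$, and we may ignore it. Let $K$ act on the unit sphere of $\kk$, and let $p_0$ be a fixed point of $f$. Its distance from the axis of $F_0$ is $\lesssim r$. As $r^2\ll\beta$, the element $g$ moves $p_0$ by at least $\beta/2$.

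Put $w_0=g$ and $w_{i+1}=w_if^{10}w_i^{-1}$, and let $b_i$ be the distance from $p_0$ to $w_ip_0$. Then $b_{i+1}=(10+o(1))\phi b_i$. If $p$ is within $b_i$ of $p_0$, then some $f^{l}w_if^kw_i^{-1}$, with $0\le k,l\le2\pi/\phi$, takes $p_0$ to within $3\phi b_i<b_{i+1}$ of $p$: choose $k$ to adjust the distance from $p_0$, and $l$ to adjust the direction. Apply the inverse of this element to $p$, and continue with $i+1$. For any constant $A$, the error is less than $n^{-A}$ after $o(\log n)$ steps, and the resulting word in $f$ and $g$ has length $n^{o(1)}$. Conjugate $f$ by this word. We see that for every $p$ within $\beta/2$ of $p_0$, the conjugate $f_p$ of $f$ by an element taking $p_0$ to $p$ satisfies $\sigma(f_p)^2\lesssim Y$.

Put $s=n/2$. Let $e_j$, for $j=-s,\ldots,s$, be an orthonormal basis of $V_n$ such that rotation about $p_0$ through $\vartheta$ multiplies $e_j$ by $e^{ij\vartheta}$. Let $v_j$ be the coordinates of $v$, and put $\lambda_j=s(s+1)-j^2$. For $\xi\perp p_0$ the usual formulas for the raising and lowering operators give
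$$\ip{\xi e_j}{e_j}=0,\qquad\|\xi e_j\|^2=\tfrac12\lambda_j|\xi|^2,\qquad\|\xi^2e_j\|=O(\lambda_j|\xi|^2).$$
So $1-|\ip{e^\xi e_j}{e_j}|\ge\frac18\lambda_j|\xi|^2$ when $\lambda_j|\xi|^2$ is less than a suitable positive constant.

If $p$ has distance $b\le\beta/2$ from $p_0$, then $f_p$ is the product of such an $e^\xi$, with $|\xi|=(1+o(1))\phi b$, and a rotation about $p_0$. Averaging $\sigma(f_p)^2$ over the circle of these $p$ removes the off-diagonal terms, and gives $\sum_j|v_j|^2(1-|\ip{e^\xi e_j}{e_j}|)\lesssim Y$. Summing over $O(\log n)$ dyadic values of $b$ we find
$$\sum_j|v_j|^2\min(1,\beta^2\lambda_j)\lesssim Y.$$
For an integer $t\ge1$, rotation about $p_0$ through $2\pi t/s$ moves $e_j$ by $O(t(s-|j|)/s)=O(t\lambda_j/n^2)$. It therefore has $\sigma^2\lesssim Y$ whenever $t\lesssim n^2\beta^2$. Take $t=\lceil\min(n^2\beta^2,nr/20)\rceil$. The rotation is then small, and Lemma \ref{gap} gives $\min(n\beta^2,r)\lesssim r\sqrt{Y/D}$. Since $Y\ll D$, the lemma follows.
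\end{proof}

\subsection{Proof of Proposition \ref{cover}}
We contradict \eqref{target} by showing that
\begin{equation}\label{final}
\frac{Y_2}{n|F|}\lesssim r\sqrt{Y/D}.
\end{equation}
Let $m(Z)$ be the size of the image of $G\cap\Gamma(Z)$ in $F_0$. Define
\begin{align*}
X_0&=\min\{\omega(g):g\in G,\ 1/n\le|g|\le r\},\\
X_a&=\min\{\sigma(g)^2:g\in G,\ |g|>r\},\\
X_b&=\min\{\sigma(g)^2:g\in G,\ |g|\ge1\},
\end{align*}
where a minimum is replaced by $Y_2$ if it exceeds $Y_2$ or the set is empty. Put $X_1=\max(X_0,X_a)$ and $X_2=\max(X_1,X_b)$.

If $1\le X\ll X_0$, then the elements given by Proposition \ref{growth} have distinct images in $F_0$, by the definition of $X_0$. So $m(X_0)\gtrsim X_0$. Since $|F|\ll Y_2$, it follows that $X_0\ll Y_2$, and the first minimum is attained, say at $g_0$.

\medskip\noindent
Step 1: there is a small $g_1\in G$ with $|g_1|\ge1/n$, $\omega(g_1)\lesssim X_1$ and $n|g_1|\,m(X_1)\gtrsim X_1$.

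\noindent
If $X_a\le X_0$, take $g_1=g_0$. Otherwise $m(X_0)=1$, so that $X_0\lesssim1$. Then take $g_1=g_0^t$ with $t=\lfloor X_a/X_0\rfloor$, and apply Proposition \ref{linear}(i).

\medskip\noindent
Step 2: there is a small $g_2\in G$ with $|g_2|\ge1/n$, $\omega(g_2)\lesssim X_2$ and $n|g_2||F|\gtrsim X_2$.

\noindent
If $X_b\le X_1$, take $g_2=g_1$. Otherwise the largest angle $\vartheta$ in $G\cap\Gamma(X_1)$ satisfies $r<\vartheta<1$. Taking powers of an element with this angle shows that $X_b=O(X_1/\vartheta^2)$. The cyclic group $F_0$ has at least $m(X_1)\ge2$ elements of angle at most $2\vartheta$, so that
$$|F|\gtrsim m(X_1)/\vartheta\gtrsim m(X_1)\sqrt{X_b/X_1}.$$
Take $g_2=g_1^t$ with $t=\lfloor\sqrt{X_b/X_1}\rfloor$.

\medskip\noindent
Step 3: conclusion.

\noindent
If $X_2\gtrsim Y_2$, then Lemma \ref{gap}, applied to $g_2$, gives \eqref{final}. Otherwise $X_b\le X_2\ll Y_2$, and there is an $f\in G\cap\Gamma(X_2)$ with $|f|\ge1$. Then $F_0\ne1$, so $|F_0|\to\infty$, and the axes of $f$ and $F_0$ differ by $O(r)$. Write $\log g_2=\xi+\xi'$ as in Lemma \ref{axis}.

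\medskip\noindent
Case 1: $|\xi|\ge|\xi'|$. Apply Proposition \ref{linear}(ii), with $X'=Y_2$, to the element $g'$ of Lemma \ref{axis}. We find a small power of $g'$ with $\sigma^2\lesssim Y_2$, whose angle is $\gtrsim|g_2|Y_2/X_2\gtrsim Y_2/(n|F|)$. Lemma \ref{gap} gives \eqref{final}.

\medskip\noindent
Case 2: $|\xi|<|\xi'|$. Apply Lemma \ref{polar} to $g_2^t$, where $t=\lfloor\sqrt{Y_2/X_2}\rfloor$. Here $\beta\ge t|g_2|/2$, and $n|g_2|\ge1$, so that
$$n\beta^2\gtrsim|g_2|Y_2/X_2\gtrsim Y_2/(n|F|).$$
Again \eqref{final} follows. This proves Proposition \ref{cover}, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Ba} W. Banaszczyk,
{\em New bounds in some transference theorems in the geometry of numbers},
Math. Ann. {\bf 296} (1993) 625--635.

\bibitem{BP9} A. E. Brouwer \& M. Popoviciu,
{\em The invariants of the binary nonic},
J. Symb. Comput. {\bf 45} (2010) 709--720.

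\bibitem{BP10} A. E. Brouwer \& M. Popoviciu,
{\em The invariants of the binary decimic},
J. Symb. Comput. {\bf 45} (2010) 837--843.

\bibitem{CF} K. L. Chung \& W. H. J. Fuchs,
{\em On the distribution of values of sums of random variables},
Mem. Amer. Math. Soc. {\bf 6} (1951).

\bibitem{De} H. Derksen,
{\em Polynomial bounds for rings of invariants},
Proc. Amer. Math. Soc. {\bf 129} (2001) 955--963.

\bibitem{DEN} J. Dixmier, P. Erd\H{o}s \& J.-L. Nicolas,
{\em Sur le nombre d'invariants fondamentaux des formes binaires},
C. R. Acad. Sci. Paris S\'er. I {\bf 305} (1987) 319--322.

\bibitem{Fo} J. Fogarty,
{\em On Noether's bound for polynomial invariants of a finite group},
Electron. Res. Announc. Amer. Math. Soc. {\bf 7} (2001) 5--7.

\bibitem{Gl} A. M. Gleason,
{\em Groups without small subgroups},
Ann. of Math. {\bf 56} (1952) 193--212.

\bibitem{GKR} K. Grove, H. Karcher \& E. A. Ruh,
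{\em Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems},
Math. Ann. {\bf 211} (1974) 7--21.

\bibitem{Ho} R. Howe,
{\em ``The Classical Groups'' and invariants of binary forms},
Proc. Sympos. Pure Math. {\bf 48} (1988) 133--166.

\bibitem{Jo} C. Jordan,
{\em M\'emoire sur les covariants des formes binaires},
J. Math. Pures Appl. (3) {\bf 2} (1876) 177--232; second memoir, {\bf 5} (1879) 345--378.

\bibitem{Kac} V. G. Kac,
{\em Root systems, representations of quivers and invariant theory},
pp. 74--108 in: Invariant Theory, Springer LNM 996, Berlin, 1983.

\bibitem{Kad} H. Kadish,
{\em Counting generating invariants under semisimple group and torus actions},
arXiv:1106.2762.

\bibitem{Ki} A. Yu. Kitaev,
{\em Quantum computations: algorithms and error correction},
Russian Math. Surveys {\bf 52} (1997) 1191--1249.

\bibitem{LO} R. Lercier \& M. Olive,
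{\em Covariant algebra of the binary nonic and the binary decimic},
arXiv:1509.08749.

\bibitem{Ol} J. E. Olson,
{\em Sums of sets of group elements},
Acta Arith. {\bf 28} (1975) 147--156.

\bibitem{Po} V. L. Popov,
{\em Homological dimension of algebras of invariants},
J. Reine Angew. Math. {\bf 341} (1983) 157--173.

\end{thebibliography}
\end{document}
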